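\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hL}{\widehat{\mathcal{L}}}
\newcommand{\uP}{\underline{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
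\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{\bf Finite length modules over shifted quantum affine algebras\\ and cluster algebras: all Cartan types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Geiss, Hernandez and Leclerc embedded a cluster algebra $\cA_{w_0}$ of infinite rank, with dense image, in the completed Grothendieck ring of a category $\cO_\Z$ of modules over shifted quantum affine algebras. We prove, in every Cartan type and over $\Z$, the conjecture that this image is exactly the Grothendieck ring of the modules of finite length. This was known in types $A,D,E$. We show that every simple class is a Laurent polynomial with nonnegative coefficients in every cluster, and we describe the ring in terms of a simply-laced algebraic group. Finally, for every Weyl group element $w$, we identify the upper cluster algebra of $\cA_w$ with the Grothendieck ring of an explicit subcategory of $\cO_\Z$.
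\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This paper is concerned with the cluster structures which Geiss, Hernandez and Leclerc \cite{GHL1,GHL2} have found in the representation theory of shifted quantum affine algebras.

Let $\g$ be a simple complex Lie algebra with Weyl group $W$. The shifted quantum affine algebras $U_q^\mu(\widehat\g)$ of Finkelberg and Tsymbaliuk \cite{FT} are indexed by the coweights $\mu$ of $\g$. Hernandez \cite{H} defined a category $\cO^{\rm sh}$ of modules over these algebras, and made its completed Grothendieck group into a ring by means of a fusion product. Let $\cO_\Z$ be the subcategory obtained by imposing an integrality condition on spectral parameters. In \cite{GHL1,GHL2} a cluster algebra $\cA_w$ of infinite rank is attached to each $w\in W$. The main result \cite[Theorems 9.4 and 11.10]{GHL2} says that for the longest element $w_0$, and after adjoining some invertible classes, $\cA_{w_0}$ is a dense subring of $K_0(\cO_\Z)$.

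Density does not tell us which classes lie in the cluster algebra. The expected answer \cite[Conjecture 6.5]{HZ}, \cite[Remark 11.12]{GHL2} is that $\cA_{w_0}$ is the Grothendieck group of the subcategory $\cO^f_\Z$ of modules of finite length, which is a ring by a theorem of Hernandez and Zhang \cite{HZ}. In types $A,D,E$ this was proved by Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes \cite{KLLPW}. They compute the complexified Grothendieck ring using categorical actions for truncated shifted Yangians, and compare it with the geometric model of $\C\otimes\cA_{w_0}$ due to Francone and Leclerc \cite{FL}. Types $B,C,F,G$ were left open.

Here we prove the conjecture for every $\g$, by a different method. Let $\ell_g$ be the normalized $q$-characters of the simple objects of $\cO_\Z$, and let $\cU_w$ be the upper cluster algebra of $\cA_w$. Our main result (Theorem~\ref{thm:main}) is the equality
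\[
\cA_{w_0}\;=\;\bigoplus_g\Z\,\ell_g\;=\;\cU_{w_0}.
\]

After fixing notation in \S\ref{sec:def}, we show in \S\ref{sec:words} that the quivers of \cite{GHL2} come from signed words in the simply-laced diagram which unfolds that of $\g$. For types $A,D,E$ this point of view is due to Qin \cite{Q2}. For $w=e$ it is familiar from \cite{FO,FHOO,KKOP}, and unfolded quivers also occur in \cite[Remark 3.5, \S5.3, Appendix A]{GHL2}. In \S\ref{sec:upper} we deduce that $\cA_{w_0}=\cU_{w_0}$, which over $\C$ and in types $A,D,E$ is a result of \cite{FL}.

The central step is to prove that the class of an arbitrary simple module, which is in general an infinite series, is a Laurent polynomial in each cluster. In \S\ref{sec:trunc} we show that every truncation of this series is, up to a monomial, the class of a finite-dimensional simple module. In \S\ref{sec:exp} we use Qin's freezing theorem \cite{Q1} to truncate clusters as well. The finite-dimensional monoidal categorification theorem \cite{KKOP,HL2,H} then gives a bound on the Laurent expansions which is uniform in the truncation. It follows that every $\ell_g$ is a Laurent polynomial with nonnegative coefficients in every cluster (Theorem~\ref{thm:pos}).

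In \S\ref{sec:struct} we show that the Grothendieck ring is a polynomial ring over $\Z[\sG]$ in the classes of the fundamental $U_q(\widehat\g)$-modules, where $\sG$ is the simply connected group of the unfolded type (Theorem~\ref{thm:struct}). Finally, in \S\ref{sec:w} we treat an arbitrary $w\in W$. We show that $\cU_w$ is the Grothendieck ring of the finite length modules whose weights are unbounded only in the directions prescribed by the inversions of $w$ (Theorem~\ref{thm:w}). As far as we know, Theorems~\ref{thm:pos} and~\ref{thm:w} are new in types $A,D,E$ too.

\section{Definitions}\label{sec:def}

\subsection{The basic quiver and pointed series}

We follow the notation of \cite{GHL2}. Thus $(c_{ij})_{i,j\in I}$ is the Cartan matrix of $\g$, $(d_i)$ its minimal symmetrizer, $b_{ij}=d_ic_{ij}$ and $t=\max d_i$. We write $P$ for the weight lattice and define $\nu$ by $w_0\alpha_i=-\alpha_{\nu(i)}$. We put $H=th^\vee$, where $h^\vee$ is the dual Coxeter number, and $\N=\Z_{\ge0}$. The number $q\in\C^*$ is not a root of unity.

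The basic quiver $\Gamma$ is one of the two components of the quiver on $I\times\Z$ with arrows $(i,r)\to(j,r+b_{ij})$ for $b_{ij}\neq0$. Its vertex set is $V$. Let $\Z^{(V)}$ be the free abelian group with basis $(e_v)_{v\in V}$. Let $[P]\subset[\uP]$ be the group rings of $P$ and $\uP=\frac1{2t}P$. We renormalize the prefundamental $\ell$-weights by
\[
x_{i,r}=\Big[-\frac{r}{2d_i}\varpi_i\Big]\Psi_{i,q^r},\qquad((i,r)\in V),
\]
and we say that $x_{i,r}$ has weight $-\frac r{2d_i}\varpi_i$. The usual variables of the theory of $q$-characters become
\[
Y_{i,p}:=Y_{i,q^p}=\frac{x_{i,p-d_i}}{x_{i,p+d_i}},\qquad
y_{i,r}:=A_{i,q^r}^{-1}=\prod_{j:\,b_{ij}\ne0}\frac{x_{j,r+b_{ij}}}{x_{j,r-b_{ij}}}.
\]
The weight of $y_{i,r}$ is $-\alpha_i$.

For a seed $\Sigma$ with variables $z_v$, we define the monomials $\hat y_v$ and the exchange matrix $B_\Sigma$ by
\[
\hat y_v=\prod_{v\to u}z_u\prod_{u\to v}z_u^{-1}=z^{B_\Sigma e_v}.
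\]
For the seed $\Sigma_e=(\Gamma,(x_v))$ we have $\hat y_v=y_v$, and we write $B=B_{\Sigma_e}$. All our exchange matrices are injective on finitely supported vectors (Lemma~\ref{lem:supp}). Sequences of mutations are always finite.

Let $\Z[[y]]$ be the ring of power series in the $y_v$ with finitely many terms in each total degree. Let $\hL$ be the integral domain of finite sums of series $x^gf$, with $g\in\Z^{(V)}$ and $f\in\Z[[y]]$. If $f$ has constant term $1$, we call $x^gf$ \emph{pointed of degree $g$}. Pointed series are invertible. For a finite set $J\subset V$, the \emph{truncation} of a pointed series is
\[
\pi_J(x^gf)=x^g\cdot f|_{y_v=0\ (v\notin J)} .
\]
It is multiplicative, and a pointed series is determined by its truncations.

\begin{Lem}\label{lem:pointed}
Let $Z_1,\dots,Z_m$ be pointed with distinct degrees $g_1,\dots,g_m$, and let $a_1,\dots,a_m$ be nonzero integers. Then $\sum a_kZ_k$ is pointed of degree $g$ if and only if all $g_k$ lie in $g+B\N^{(V)}$, and $g_k=g$, $a_k=1$ for some $k$.
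\end{Lem}

\begin{proof}
Order the degrees by $g+Bn\le g$ for $n\ge0$. If $g_k$ is maximal among $g_1,\dots,g_m$, then $x^{g_k}$ has coefficient $a_k$ in the sum. This gives necessity, and sufficiency is clear.
\end{proof}

The same definitions and lemma apply to any of our seeds $\Sigma$ in place of $\Sigma_e$. By \cite{FZ2,DWZ}, a cluster monomial is pointed with respect to each seed of its cluster algebra, its degree being its $g$-vector, and the $g$-vectors of a cluster are linearly independent.

\subsection{Simple classes}

For $g\in\Z^{(V)}$ let $L(g)$ be the simple module of highest $\ell$-weight $\Psi^g=\prod\Psi_{i,q^r}^{g_{i,r}}$. Up to twists by the invertible modules $[\lambda]$, $\lambda\in P$, these are the simple objects of $\cO_\Z$. We put
\[
\ell_g=x^g\,\Psi^{-g}\,\chi_q(L(g)),\qquad \cR=\bigoplus_{g\in\Z^{(V)}}\Z\,\ell_g .
\]
By \cite{H} and \cite[\S11.2]{GHL2}, $\ell_g$ is pointed of degree $g$ with nonnegative coefficients, and $\chi_q$ identifies $[\uP]\otimes_{[P]}K_0(\cO^f_\Z)$ with $[\uP]\otimes_\Z\cR$. A product of simple $q$-characters is the $q$-character of a fusion product. Hence there is a unique expansion
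\begin{equation}\label{eq:fusion}
\ell_{g_1}\cdots\ell_{g_k}=\sum_{n\in\N^{(V)}}m_n\,\ell_{g_1+\dots+g_k+Bn},\qquad m_n\in\N,\quad m_0=1.
\end{equation}
We shall not assume that this sum is finite.

\subsection{The cluster algebras $\cA_w$}

For $w\in W$ and $(i,r)\in V$, write $Q^w_{i,r}=\underline Q_{w(\varpi_i^\vee),q^r}\in\hL$ for the renormalized $Q$-variable of \cite{FH2}, \cite[\S9.2]{GHL2}. We have $Q^e_{i,r}=x_{i,r}$.

To \emph{split} a vertex $v=(i,r)$ of $\Gamma$ is to replace it by an upper copy $v'$ and a lower copy $v''$, with an arrow $v'\to v''$. The upper copy inherits the outgoing vertical arrow and the incoming oblique arrows, and the lower copy inherits the other arrows. Moreover, a path $v''\to u\to v'$ is added for $u=(j,r)$ when $c_{ij}=-2$, and for $u=(j,r\pm1)$ when $c_{ij}=-3$.

Let $\bi=(i_1,\dots,i_m)$ be a reduced word for $w$, and let $\br=(r_1\gg\dots\gg r_m)$ satisfy $(i_k,r_k)\in V$. The quiver $\Gamma_{\bi,\br}$ of \cite[\S3]{GHL2} is obtained by splitting, at step $k$, the vertices $(i_k,r_k-2a)$ for $0\le a<d_{i_k}$. In the seed $\Sigma_{\bi,\br}$, a vertex coming from $(i,r)$ carries the variable $Q^{s_{i_1}\cdots s_{i_k}}_{i,r}$. Here $k$ is the last step which created an arrow $v'\to v''$ above this vertex on the same vertical line, and $k=0$ if there is none. Let $\cA_w\subset\cU_w\subset\hL$ be the cluster algebra and the upper cluster algebra of this seed, over $\Z$.

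For $w=w_0$ we call these seeds \emph{standard}, and write $\cA=\cA_{w_0}$ and $\cU=\cU_{w_0}$. We fix one standard seed $\Sigma_0$. For $N\in\Z$, let $\Sigma_N$ be the standard seed obtained from it by subtracting $2tN$ from every $r_k$. Above any given height, $\Sigma_N$ coincides with $\Sigma_e$ for $N\gg0$. We use the following results.

\begin{Thm}[\cite{GHL2}]\label{thm:GHL}
\begin{enumerate}
\item[\rm(a)] The variables of a standard seed are algebraically independent. Mutation at the lower copies created at step $k$ replaces $r_k$ by $r_k-2d_{i_k}$. All standard seeds with the same $\bi$ are mutation equivalent.
\item[\rm(b)] Each $Q^w_{i,r}$ is pointed. Each $-e_v$, $v\in V$, is the degree of some $Q^{w_0}_{i,r}$.
\item[\rm(c)] The $g$-vector with respect to $\Sigma_N$ of a given variable of $\Sigma_0$ is equal to its degree, for $N\gg0$.
\item[\rm(d)] If $ws_i>w$, then $Q^{ws_i}_{i,r}=\sum_{a\ge0}M_a$, where $M_a$ is a Laurent monomial in the $Q^w_{j,s}$ with $s\le r+1$, and $M_a/M_0$ has highest weight $-a\,w(\alpha_i)$.
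\end{enumerate}
\end{Thm}

In \cite{GHL2}, see Lemma 3.2, Theorem 9.4 and Remark 9.5 for (a); \S9.1 and Theorem 7.8 for (b); Lemma 6.2 with \S9.1 and \S9.3 for (c); Lemma 10.1 and Proposition 10.3 for (d).

For any $w$, each finite part of $\Sigma_{\bi,\br}$ is part of a standard seed: complete $\bi$ to a reduced word for $w_0$ and take $r_{m+1}\ll0$. So the cluster variables of $\cA_w$ are cluster variables of $\cA$.

\begin{Thm}[\cite{KKOP,HL2,H}, see {\cite[Theorem 11.13]{GHL2}}]\label{thm:fd}
Every cluster monomial of $\cA_e$ is one of the $\ell_g$.
\end{Thm}

\section{Quivers and signed words}\label{sec:words}

\subsection{Signed words}

A \emph{column} is a subset $\{i\}\times(r+2d_i\Z)$ of $V$. There are $d_i$ columns over each $i\in I$. Two distinct columns are \emph{adjacent} if they are joined by an arrow of $\Gamma$. This makes the set of columns into a simply-laced Dynkin diagram. It is the diagram of $\g$ in types $A,D,E$, and it has type
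\[
A_{2n-1},\ D_{n+1},\ E_6,\ D_4\qquad\text{for $\g$ of type}\qquad B_n,\ C_n,\ F_4,\ G_2 .
\]
Let $\sW$ be its Weyl group, $\sw_0$ the longest element, and $\sigma$ the diagram automorphism induced by $(i,r)\mapsto(i,r+2)$.

A \emph{signed word} is a sequence of positive letters $\imath$ and negative letters $\bar\imath$, where $\imath$ is a column. We write it from top to bottom, placing each letter on a vertical line attached to its column. The letters divide these lines into \emph{strings}. Our words are finite or bi-infinite, and in the second case all strings are bounded. A \emph{cut} is a position between two consecutive letters, or at an end of a finite word. The \emph{slice} of a cut is the set of strings crossing it.

\begin{Def}
The quiver of a signed word has the strings as vertices. A positive letter, with string $u$ above it and $v$ below it, contributes an arrow $v\to u$. It also contributes half arrows $u\to c\to v$ for each string $c$ which passes by it in an adjacent column. A negative letter contributes the opposite arrows. The contributions are added, and opposite arrows cancel. In a finite word the unbounded strings are frozen.
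\end{Def}

This is the amalgamation of \cite{FG}. The effect of the following moves is well known \cite{FG,SW} and is checked locally.
\begin{enumerate}
\item[(M1)] Exchanging two consecutive letters in different columns does not change the quiver, provided that they have opposite signs or that the columns are not adjacent.
\item[(M2)] The move $\imath\,\bar\imath\leftrightarrow\bar\imath\,\imath$ is the mutation at the string $u$ between the two letters. If $p$ and $v$ are the strings above and below $u$, and $c$ runs over the strings passing by $u$ in adjacent columns, the exchange relation is $z_uz'_u=z_pz_v+\prod_cz_c$.
\item[(M3)] For adjacent $\imath,\jmath$, the move $\imath\,\jmath\,\imath\to\jmath\,\imath\,\jmath$ is the mutation at the string between the two letters $\imath$. The same holds for negative letters.
\end{enumerate}

\begin{Lem}\label{lem:supp}
Let $B'$ be the exchange matrix of a bi-infinite signed word, and let $n\neq0$ be a finitely supported vector. Let $v$ be the string of $\supp n$ whose lower end is lowest, and $v^-$ the next string below $v$. Then $(B'n)_{v^-}=\pm n_v$. The symmetric statement holds at the top. In particular $B'n\ne0$.
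\end{Lem}

\begin{proof}
Every neighbour of $v^-$ other than $v$ has its lower end below that of $v$.
\end{proof}

\subsection{Unfolding}\label{ssec:unfold}

For each $(i,r)\in V$, put positive letters at the heights $r\pm d_i$ of its column. Reading the letters by decreasing height gives a bi-infinite word $\bp$. Its strings are indexed by $V$, and its letters by the variables $Y_{i,p}$. Letters of equal height lie in non-adjacent columns, so their order is immaterial.

\begin{Prop}\label{prop:unfold}
The quiver of $\bp$ is $\Gamma$. The quiver $\Gamma_{\bi,\br}$ is that of the word obtained from $\bp$ by inserting a negative letter in the string of each split vertex. If $\bi$ is a reduced word for $w_0$, the negative letters form a reduced word for $\sw_0$.
\end{Prop}

\begin{proof}
In a positive word, two strings in adjacent columns are joined exactly when they overlap without being nested, and the arrow goes from the higher to the lower one. Take adjacent columns over $i$ and $j$ with $d_i\le d_j$, so that $b_{ij}=-d_j$. The ends of the string $(j,s)$ are at the heights of the midpoints of the strings $(i,s\pm d_j)$. Every other string of the first column is nested in $(j,s)$ or disjoint from it. So the arrows between the two columns are $(i,s+d_j)\to(j,s)\to(i,s-d_j)$, as in $\Gamma$. The vertical arrows clearly agree.

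Now insert a negative letter in a string $v$, dividing it into $v'$ and $v''$. In an adjacent column, let $c'$ and $c''$ be the strings passing by the upper and the lower end of $v$. Adding up the half arrows, we find that the arrows between this column and $\{v',v''\}$ are $c'\to v'$ and $v''\to c''$. If $c'\ne c''$, these are the inherited oblique arrows. If $c'=c''$, then $v=(i,r)$ is nested in $c'$. This happens exactly for $c'=(j,r)$ with $c_{ij}=-2$, and for $c'=(j,r\pm1)$ with $c_{ij}=-3$. So insertion is splitting.

Finally, sending $s_i$ to the product of the reflections of the columns over $i$ gives the usual folding isomorphism $W\cong\sW^\sigma$. It takes reduced words to reduced words and $w_0$ to $\sw_0$.
\end{proof}

The next lemma is a case of the combinatorics of \cite{FO}.

\begin{Lem}\label{lem:block}
The factor $\bb$ of $\bp$ formed by the letters with height in $(-H,0]$ is a reduced word for $\sw_0$.
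\end{Lem}

\begin{proof}
In types $A,D,E$, it is the classical bipartite reduced word. In the other types, two consecutive heights contain one letter from each $\sigma$-orbit. Let $c$ be the product of the letters of heights $0$ and $-1$. The product of $\bb$ is then $(c\sigma^{-1})^{H/2}\sigma^{H/2}$. By \cite[\S7]{Sp}, the twisted Coxeter element $c\sigma^{-1}$ has characteristic polynomial
\[
X^{2n-1}+1,\qquad X^{n+1}+1,\qquad X^6-X^3+1,\qquad X^4-X^2+1
\]
for $\g$ of type $B_n,C_n,F_4,G_2$, while $H/2=2n-1,\ n+1,\ 9,\ 6$. Hence $(c\sigma^{-1})^{H/2}=-1$, and the product of $\bb$ sends all positive roots to negative roots. The number of letters is $|I|H/2$, which is the length of $\sw_0$.
\end{proof}

Consider all shuffles of $\bp$ with the negative subword of $\Sigma_0$. They are connected by exchanges of consecutive letters of opposite signs, which are moves (M1) or (M2). Two sequences of exchanges with the same ends differ by cancellations and by permutations of exchanges involving disjoint pairs of letters. Such exchanges commute on seeds, since they never mutate at two adjacent vertices. So each shuffle carries a well defined seed of $\cA$. By Theorem~\ref{thm:GHL}(a), the $\Sigma_N$ are among these seeds. Comparing with $N\gg0$ and $N\ll0$ gives the following.

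\begin{Lem}\label{lem:shuffle}
If all negative letters of a shuffle lie below a cut, the strings above or crossing this cut carry the variables $x_{i,r}$. If they all lie above a cut, the strings below or crossing it carry the variables $Q^{w_0}_{i,r}$. \qed
\end{Lem}

We fix a shuffle in which all negative letters have been moved into $\bb$. It contains as a factor a double reduced word $\bc$ for $(\sw_0,\sw_0)$, that is, a shuffle of a positive and a negative reduced word for $\sw_0$.

\begin{example}
In type $B_2$ the columns $1',2,1''$ form a diagram of type $A_3$, and $\bp$ is periodic with period $1'\,2\,1''\,2$. Here $H=6$, and $1'\,2\,1''\,2\,1'\,2$ is indeed a reduced word for the longest element of $\mathfrak S_4$.
\end{example}

\section{Upper cluster algebras}\label{sec:upper}

\subsection{Adding a letter}

Let $\Sigma=(z_v)$ be any seed whose quiver is that of a bi-infinite signed word. Let $\cA(\Sigma)$ and $\cU(\Sigma)$ be its cluster algebra and its upper cluster algebra, and let $E_v$ be the exchange binomial at $v$. Write a Laurent polynomial $f$ as $\sum_ac_az_v^a$, where the $c_a$ do not involve $z_v$. Then $f$ remains a Laurent polynomial after mutation at $v$ if and only if
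\begin{equation}\tag{$L_v$}
E_v^{-a}\ \text{ divides }\ c_a\ \text{ for every } a<0.
\end{equation}
For finite seeds of full rank, a Laurent polynomial satisfying $(L_v)$ at all mutable vertices is a Laurent polynomial in every cluster \cite[Corollary 1.9]{BFZ}. By Lemma~\ref{lem:supp}, this applies after freezing all but finitely many vertices of $\Sigma$. So $\cU(\Sigma)$ consists of the Laurent polynomials which satisfy all the conditions $(L_v)$.

For a finite factor $\ba$ of our word, let $\cF(\ba)$ be the field generated by the variables on the strings of $\ba$, and put $\cU(\ba)=\cU(\Sigma)\cap\cF(\ba)$. Moves inside $\ba$ change neither of them. If $v$ is an unbounded string of $\ba$, then exactly one monomial of $E_v$ contains the variable of the next string outside $\ba$. Hence $E_v$ divides no nonzero Laurent polynomial lying in $\cF(\ba)$. It follows that $\cU(\ba)$ consists of the Laurent polynomials in $\cF(\ba)$ which are polynomial in the variables of the unbounded strings and satisfy $(L_v)$ at the bounded ones. This is the upper cluster algebra of $\ba$, with frozen variables not inverted.

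\begin{Lem}\label{lem:add}
Let $\ba'$ be obtained from $\ba$ by adjoining the next letter at one end. Let $u$ be the string of $\ba$ ending at this letter, and $v$ the new string. Let $\delta\in\cU(\ba)$ be nonzero, and suppose that
\[
\theta\in\cU(\Sigma)[\delta^{-1}],\qquad \theta\in z_v/z_u+\cF(\ba).
\]
Then $\cU(\ba')[\delta^{-1}]$ is the polynomial ring in $\theta$ over $\cU(\ba)[\delta^{-1}]$.
\end{Lem}

\begin{proof}
A nonzero $f\in\cU(\ba')$ is a polynomial in $z_v$, say of degree $d$ with leading coefficient $f_d$. We claim that $z_u^df_d\in\cU(\ba)$. If $k$ is a bounded string of $\ba$, then $E_k$ does not involve $z_v$, so $(L_k)$ passes from $f$ to $z_u^df_d$. If $k\ne u$ is unbounded in $\ba$, it is unbounded in $\ba'$, so $f_d$ is polynomial in $z_k$. Finally write $f=\sum c_az_u^a$. The exponents of $z_v$ in $c_a$ lie between $0$ and $d$, and $z_v$ occurs in exactly one monomial of $E_u$. So $(L_u)$ forces $c_a=0$ for $a<-d$. This proves the claim.

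Now $f-z_u^df_d\,\theta^d$ lies in $\cU(\ba')[\delta^{-1}]$ and has degree less than $d$ in $z_v$. We conclude by induction on $d$, noting that $\theta$ is transcendental over $\cF(\ba)$.
\end{proof}

\subsection{Localization at a slice}

The elements $\theta$ of the next lemma are versions of the fundamental variables of \cite{Q2}. The proof uses the reflections of \cite{SW}.

\begin{Lem}\label{lem:theta}
Consider a seed attached to a finite signed word $a_1\cdots a_n$. Let $S$ be its top slice, and let $u,v$ be the strings above and below $a_n$. There is an element
\[
\theta\in z_v/z_u+\cF(a_1\cdots a_{n-1})
\]
which is the product of a cluster variable, possibly frozen, and a Laurent monomial in the $z_s$, $s\in S$.
\end{Lem}

\begin{proof}
If $n=1$, then $u\in S$ and we take $\theta=z_v/z_u$. Let $n>1$.

We may change the sign of $a_1$. Indeed, let $s\in S$ be the string above $a_1$, and replace at the same time $z_s$ by $z_s^{-1}\prod_cz_c$, where $c$ runs over the strings of $S$ in adjacent columns. This leaves $\hat y_k$ unchanged for every bounded string $k$, and it only alters the rows of the exchange matrix indexed by $S$. By the separation formula \cite[Corollary 6.3]{FZ2}, cluster variables change only by Laurent monomials in the variables of $S$. The field $\cF(a_1\cdots a_{n-1})$ and the variables $z_u,z_v$ do not change.

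So we can assume that some letter has the sign opposite to that of $a_n$. We bring the last such letter to position $n-1$ by moves (M1), (M2) inside $a_1\cdots a_{n-1}$, which do not affect the statement. Now exchange $a_{n-1}$ and $a_n$, and apply induction to $a_1\cdots a_{n-2}a_n$. If the two letters lie in different columns, this gives the required $\theta$. Otherwise, in the notation of (M2), it gives $\theta\in z'_u/z_p+\cF(a_1\cdots a_{n-2})$, and
\[
\frac{z'_u}{z_p}=\frac{z_v}{z_u}+\frac{\prod_cz_c}{z_uz_p}\ \in\ \frac{z_v}{z_u}+\cF(a_1\cdots a_{n-1}).\qedhere
\]
\end{proof}

\begin{Prop}\label{prop:loc}
Let $\delta$ be the product of the variables on a slice of $\Sigma$. Then $\cU(\Sigma)\subset\cA(\Sigma)[\delta^{-1}]$.
\end{Prop}

\begin{proof}
We show that $\cU(\ba)\subset\cA(\Sigma)[\delta^{-1}]$ for every finite factor $\ba$ containing the given cut. For the empty factor, $\cU(\ba)$ is the polynomial ring on the slice. When a letter is added at the bottom, apply Lemma~\ref{lem:theta} to the letters below the cut, and then Lemma~\ref{lem:add}. Letters added at the top are treated in the same way, since reversing a word and changing all its signs preserves the quiver.
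\end{proof}

\subsection{Generalized minors}

As in the theory of locally acyclic cluster algebras \cite{M1}, we now cover the spectrum of $\cA$ by such localizations.

Let $\sG$ be the split simply connected group scheme over $\Z$ attached to the diagram of columns. Let $\sT$ be a maximal torus, $\sN^\pm$ opposite maximal unipotent subgroups, and $\omega_\imath$ the fundamental weights. Define $\Delta_\imath\in\Z[\sG]$ by $\Delta_\imath(n^-hn^+)=h^{\omega_\imath}$. The generalized minors \cite{FZ1} are
\[
\Delta_{\su\omega_\imath,\sv\omega_\imath}(\gamma)=\Delta_\imath(\bar\su^{-1}\gamma\,\bar\sv),\qquad(\su,\sv\in\sW),
\]
where $\bar\su,\bar\sv\in\sG(\Z)$ are the standard lifts. Let $\cM\subset\Z[\sG]$ be the subring which they generate.

\begin{Lem}\label{lem:unit}
The elements $\delta_\sv=\prod_\imath\Delta_{\omega_\imath,\sv\omega_\imath}$, $\sv\in\sW$, generate the unit ideal of $\cM$.
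\end{Lem}

\begin{proof}
Let $\mathfrak p$ be a maximal ideal of $\cM$. Let $K$ be the fraction field of $\Z[\sG]$, and choose a valuation ring $O$ of $K$ which dominates $\cM_{\mathfrak p}$. The flag scheme $\sN^-\sT\backslash\sG$ is proper over $\Z$, so each of its $K$-points extends to an $O$-point. As $O$ is local, this point lies in one of the $\sW$-translates of the big cell. Thus
\[
\sG(K)=\bigcup_{\sv\in\sW}\sN^-(K)\,\sT(K)\,\sN^+(O)\,\bar\sv^{-1}.
\]
Let $\gamma\in\sG(K)$ be the generic point, and write accordingly
\[
\gamma=n_1^-h_1n_1^+\bar\sv_1^{-1},\qquad \bar\sw_0^{-1}\gamma=n_2^-h_2n_2^+\bar\sv_2^{-1}.
\]
For each fundamental weight $\omega$, the elements $h_1^\omega=\Delta_{\omega,\sv_1\omega}$ and $h_2^\omega=\Delta_{\sw_0\omega,\sv_2\omega}$ lie in $\cM\subset O$. On the other hand,
\[
(n_1^-h_1)^{-1}\cdot\bar\sw_0\,n_2^-h_2\,\bar\sw_0^{-1}
= n_1^+\bar\sv_1^{-1}\bar\sv_2(n_2^+)^{-1}\bar\sw_0^{-1}\ \in\ \sG(O).
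\]
Evaluating $\Delta_\imath$ gives $h_1^{-\omega_\imath}h_2^{\sw_0\omega_\imath}\in O$. Since $-\sw_0\omega_\imath$ is a fundamental weight, it follows that $h_1^{\omega_\imath}$ is a unit of $O$, for every $\imath$. Hence $\delta_{\sv_1}\notin\mathfrak p$.
\end{proof}

\begin{Thm}\label{thm:AU}
We have $\cA=\cU$.
\end{Thm}

\begin{proof}
Consider a cut in a double reduced word for $(\sw_0,\sw_0)$. Let $\su$ be the product of the negative letters above it, read downwards, and $\sv$ the product of the positive letters below it, read upwards. Following \cite{BFZ}, label its slice by the minors $\Delta_{\su\omega_\imath,\sv\omega_\imath}$. The minors on the strings of one word are algebraically independent \cite[Theorem 1.12]{FZ1}. They are unchanged by (M1), and they satisfy the exchange relations of (M2) and (M3) by \cite[Theorems 1.16 and 1.17]{FZ1}.

Identify the minors of the word $\bc$ of \S\ref{ssec:unfold} with the cluster variables on its strings. Any two double reduced words are connected by moves, and every pair $(\su,\sv)$ occurs at a cut of one of them. So every minor becomes a cluster variable of $\cA$, and $\cM\subset\cA$. Moreover each $\delta_\sv$ is the product over a slice of a seed of $\cA$ attached to a signed word. Let $f\in\cU$. By Proposition~\ref{prop:loc} there is $N$ such that $\delta_\sv^Nf\in\cA$ for all $\sv$. By Lemma~\ref{lem:unit} the $\delta_\sv^N$ generate the unit ideal of $\cA$, so $f\in\cA$.
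\end{proof}

\section{Truncated $q$-characters}\label{sec:trunc}

\subsection{Locality}

The next lemma is close to the description of $q$-characters by residues in \cite{N,HN}, and to the use of truncated $q$-characters in \cite{HL2}. We give a direct proof, decomposing the raising operators as in \cite{MY}.

\begin{Lem}\label{lem:local}
Write $\ell_g=x^g\sum_nc_n(g)\,y^n$.
\begin{enumerate}
\item[\rm(a)] If $h\in\N^{(V)}$, then $c_n(g+h)\le c_n(g)$.
\item[\rm(b)] The number $c_n(g)$ depends only on the restriction of $g$ to $\supp n$.
\item[\rm(c)] If $L(g)$ is finite-dimensional and $J\subset V$ is finite, then $\ell_{g+h}=x^h\pi_J\ell_g$ for some $h\in\N^{(V)}$ vanishing on $J$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $L=L(g)$. We normalize the Drinfeld generators as in \cite[\S2]{HZ}, so that
\[
\phi_j^+(z)=\phi^+_{j,0}\exp\Big((q-q^{-1})\sum_{s>0}h_{j,s}z^s\Big),\qquad
[h_{j,s},x^+_{i,m}]=\frac{[sb_{ij}]_q}{s}\,x^+_{i,m+s}.
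\]
Fix $i\in I$ and a weight $\lambda$, and let $X\subset\operatorname{Hom}(L_\lambda,L_{\lambda+\alpha_i})$ be the finite-dimensional span of the $x^+_{i,m}$, $m\in\Z$. A multiple $T$ of $\operatorname{ad}h_{i,1}$ acts on $X$ by $x^+_{i,m}\mapsto x^+_{i,m+1}$. It is invertible, and $\operatorname{ad}h_{j,s}=s^{-1}[sb_{ij}]_q\,T^s$ on $X$. Let $X_{i,a}$ be the generalized eigenspace of $T$ for $a\in\C^*$. By the formula for $\phi^+_j(z)$, its elements send the $\ell$-weight space of any $\Psi$ to that of $\Psi A_{i,a}$.

Let $\xi\ne0$ be a vector of $\ell$-weight $\Psi^gy^n$. As $L$ is simple, some product of operators from spaces $X_{i_1,a_1},\dots,X_{i_k,a_k}$ sends $\xi$ to a nonzero highest weight vector. For any such product we have $\prod A_{i_p,a_p}^{-1}=y^n$. The $A_{i,a}$ are multiplicatively independent, so the pairs $(i_p,a_p)$ which occur are exactly the $(i,q^r)$ with $(i,r)\in\supp n$.

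For $h\in\N^{(V)}$ put $p_i(z)=\prod_r(1-q^rz)^{h_{i,r}}$. Pull $L$ back along the shift homomorphism \cite{FT}, \cite[\S2.3]{HZ}
\[
x_i^+(z)\mapsto p_i(z)x_i^+(z),\qquad x_i^-(z)\mapsto x_i^-(z),\qquad\phi_i^\pm(z)\mapsto p_i(z)\phi_i^\pm(z).
\]
We get a highest $\ell$-weight module with $q$-character $\Psi^h\chi_q(L)$ and simple quotient $L(g+h)$. This proves (a). The vector $\xi$ survives in this quotient if and only if some product of the new raising operators sends it to a nonzero highest weight vector. The new raising operators span
\[
p_i(T^{-1})X=\bigoplus_ap_i(T^{-1})X_{i,a}.
\]
The summand for $a=q^r$ is all of $X_{i,a}$ if $h_{i,r}=0$, and it is zero if $h_{i,r}\ge\dim X$.

Hence, if $h$ vanishes on $\supp n$, every $\xi\neq0$ survives and $c_n(g+h)=c_n(g)$. Comparing two vectors $g,g'$ with their componentwise maximum gives (b). For (c), take $h_v=(\dim L)^2$ when $v\notin J$ and $y_v$ occurs in $\ell_g$, and $h_v=0$ otherwise. Then $\xi$ survives exactly when $\supp n\subset J$.
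\end{proof}

\subsection{Laurent expansions of truncations}

For a finite set $J\subset V$, a \emph{$J$-seed} is a seed obtained from $\Sigma_e$ by mutations at vertices of $J$. It contains all the $x_u$ with $u\notin J$.

\begin{Prop}\label{prop:trunc}
For every $g$, the truncation $\pi_J\ell_g$ is a Laurent polynomial with nonnegative coefficients in every $J$-seed.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:local}(b), changing $g$ outside $J$ multiplies $\pi_J\ell_g$ by a Laurent monomial in the $x_u$, $u\notin J$. So we may make such changes freely. In each column, choose a vertex $v^+$ above $J\cup\supp g$ and a vertex $v^-$ below it. Adjusting $g$ at the vertices $v^+$ makes $x^g$ a Laurent monomial in the $Y_{i,p}$. Multiplying by large powers of the $x_{v^-}/x_{v^+}$ makes it a monomial. We can therefore assume that $\ell_g$ is the $q$-character of a finite-dimensional simple $U_q(\widehat\g)$-module.

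Let $v=(i,r)\in J$. By \cite[Theorem 5.1 and Corollary 5.7]{FM}, $\ell_g$ is a polynomial in the $Y_{j,p}^{\pm1}$ with $j\ne i$ and in the elements
\[
Y_{i,s-d_i}(1+y_{i,s})=\frac{x_{i,s-2d_i}(1+y_{i,s})}{x_{i,s}}.
\]
For $s\ne r$ this element is polynomial in $x_v$. For $s=r$ it is $E_v/x_v$ times a Laurent monomial in the other variables. So $\ell_g$ satisfies $(L_v)$. Now $\pi_J\ell_g$ is the part of $\ell_g$ supported on a union of cosets of the group $y_v^\Z$, and $E_v$ is $1+y_v$ up to a monomial. So $\pi_J\ell_g$ satisfies $(L_v)$ too. By \cite{BFZ} it is a Laurent polynomial in every $J$-seed.

For positivity we argue as in \cite[Proposition 2.2]{HL1}. By Lemma~\ref{lem:local}(c) we may assume that $\pi_J\ell_g=\ell_g$. Let $Z$ be a monomial in the given $J$-seed which clears the denominators of $\ell_g$. Then $Z\ell_g=\sum a_kZ_k$ for distinct cluster monomials $Z_k$ of $\cA_e$. By Theorem~\ref{thm:fd} this is the expansion \eqref{eq:fusion} of a product of two simple classes. Hence $a_k\ge0$.
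\end{proof}

\section{Cluster expansions of simple classes}\label{sec:exp}

\subsection{Truncation of clusters}

We need the following theorem of Qin, which builds on an observation of Muller \cite{M2}. A different application of freezing to $q$-characters is given in \cite{FQ}.

\begin{Thm}[{\cite[Theorem 1.1]{Q1}}]\label{thm:freeze}
Consider a finite seed $(z_v)$ with exchange matrix of full rank, a set $J$ of mutable vertices, and a cluster monomial with expansion $z^g\sum_np_n\hat y^n$, where $g$ is its extended $g$-vector. Then $z^g\sum_{\supp n\subset J}p_n\hat y^n$ is the product of a Laurent monomial in the $z_u$, $u\notin J$, and a cluster monomial of a seed obtained by mutations in $J$.
\end{Thm}

The seed $\Sigma_e$ is not a seed of $\cA$, so we first have to compare $\pi_J$ with freezing in $\Sigma_N$.

\begin{Lem}\label{lem:compare}
Every cluster monomial $z$ of $\cA$ is pointed, and the degrees of the variables of a cluster are linearly independent. Let $g$ be the degree of $z$ and let $J\subset V$ be finite. For $N\gg0$, the $g$-vector of $z$ with respect to $\Sigma_N$ is $g$, and if $z=x^g\sum p_n\hat y^n$ is its expansion in $\Sigma_N$, then
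\[
\pi_Jz=x^g\sum_{\supp n\subset J}p_n\,y^n .
\]
\end{Lem}

\begin{proof}
Write $z=\sum a_kZ_k$, where the $Z_k$ are distinct Laurent monomials of $\Sigma_0$ and $a_k\neq0$. Let $g_k$ be the degree of $Z_k$, and take $N\gg0$. By Theorem~\ref{thm:GHL}(c), $Z_k$ is also pointed of degree $g_k$ with respect to $\Sigma_N$. In particular the $g_k$ are distinct. Apply Lemma~\ref{lem:pointed} to $\Sigma_N$. It shows that the $g$-vector $g$ of $z$ is one of the $g_k$, with coefficient $a_k=1$, and that $g_k-g=B_{\Sigma_N}n_k$ with $n_k\ge0$ for all $k$. By Lemma~\ref{lem:supp}, the supports of the $n_k$ lie above a height which does not depend on $N$. Hence $B_{\Sigma_N}n_k=Bn_k$ for $N\gg0$, and $z$ is pointed of degree $g$ in $\hL$. The independence of degrees now follows from that of $g$-vectors.

Take $N$ so large that $\hat y_v=y_v$ for all $v\in J$. The $\hat y^n$ are distinct Laurent monomials of $\Sigma_N$, so they are pointed elements of $\hL$ with distinct degrees. Since $\sum p_n\hat y^n$ is pointed of degree $0$, Lemma~\ref{lem:pointed} shows that each $\hat y^n$ with $p_n\neq0$ has degree $Bn'$ for some $n'\ge0$. Thus $\hat y^n\in y^{n'}\Z[[y]]$. If $\supp n'\not\subset J$, this term disappears under truncation. If $\supp n'\subset J$, then $\hat y^{n'}=y^{n'}$ has the same degree as $\hat y^n$, so $n=n'$. Conversely, $\supp n\subset J$ implies $n'=n$. This gives the formula.
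\end{proof}

\begin{Prop}\label{prop:clusters}
\begin{enumerate}
\item[\rm(a)] A cluster monomial of $\cA$ of degree $g$ is equal to $\ell_g$.
\item[\rm(b)] Let $z_1,\dots,z_m$ belong to one cluster of $\cA$, and let $J\subset V$ be finite. There is a $J$-seed in which all the $\pi_Jz_k$ are Laurent monomials.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $z$ be a cluster monomial of degree $g$, and take $N$ as in Lemma~\ref{lem:compare}. Freeze all vertices of $\Sigma_N$ except those of $J$ and the finitely many needed to reach $z$. Keep finitely many frozen vertices, including all neighbours of mutable ones and all those involved in $z$. This seed has full rank by Lemma~\ref{lem:supp}, and for $N\gg0$ it agrees with $\Sigma_e$ around $J$. By Theorem~\ref{thm:freeze} and Lemma~\ref{lem:compare}, there is a vector $h$ vanishing on $J$ such that $x^h\pi_Jz$ is a cluster monomial of a $J$-seed.

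By Theorem~\ref{thm:fd} we have $x^h\pi_Jz=\ell_{g+h}$. Applying $\pi_J$ and Lemma~\ref{lem:local}(b) gives $\pi_Jz=\pi_J\ell_g$. As $J$ is arbitrary, this proves (a).

For (b), take $z=z_1\cdots z_m$. Then $\prod_k\pi_Jz_k$ is a Laurent monomial in some $J$-seed. By (a) and Proposition~\ref{prop:trunc}, each factor is a Laurent polynomial with coefficients in $\N$ in this seed. So each factor is a Laurent monomial.
\end{proof}

\subsection{Laurent positivity}

\begin{Thm}\label{thm:pos}
For every $g\in\Z^{(V)}$, the simple class $\ell_g$ is a Laurent polynomial with nonnegative integer coefficients in every cluster of $\cA$.
\end{Thm}

\begin{proof}
By Theorem~\ref{thm:GHL}(b) and Proposition~\ref{prop:clusters}(a), the classes $\ell_{e_v}=x_v$ and $\ell_{-e_v}$ are cluster variables. Hence
\[
M=\prod_{g_v>0}\ell_{e_v}^{\,g_v}\prod_{g_v<0}\ell_{-e_v}^{\,-g_v}
\]
belongs to $\cA$. Fix a cluster. By the Laurent phenomenon and by \eqref{eq:fusion},
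\[
M=\sum_{k=1}^pa_kZ_k=\sum_nm_n\,\ell_{g+Bn},
\]
where the $Z_k$ are distinct Laurent monomials in this cluster, $a_k\neq0$, $m_n\in\N$ and $m_0=1$. By Lemmas~\ref{lem:compare} and~\ref{lem:pointed}, the $Z_k$ have distinct degrees $g+Bn_k$ with $n_k\ge0$.

Let $J$ be a finite set containing the supports of all the $n_k$. Setting $y_v=0$ for $v\notin J$ in $x^{-g}M$, we obtain
\begin{equation}\label{eq:key}
\pi_JM=\sum_{k=1}^pa_k\,\pi_JZ_k=\sum_{\supp n\subset J}m_n\,\pi_J\ell_{g+Bn}.
\end{equation}
The last sum is finite. Indeed $\pi_JM$ is a Laurent polynomial in the $x_v$ by Proposition~\ref{prop:trunc}, while the terms of the sum have nonnegative coefficients and distinct degrees.

By Proposition~\ref{prop:clusters}(b) there is a $J$-seed in which the $\pi_JZ_k$ are Laurent monomials. They are distinct, since their degrees are. Expand \eqref{eq:key} in this seed. By Proposition~\ref{prop:trunc} there is no cancellation on the right-hand side, and $m_0=1$. Therefore
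\[
\pi_J\ell_g=\sum_{k=1}^pb_k\,\pi_JZ_k\qquad\text{with integers }\ 0\le b_k\le a_k .
\]
The integers $p$ and $a_k$ do not depend on $J$. So, along an increasing sequence of finite sets $J$ exhausting $V$, some tuple $(b_k)$ occurs infinitely often. For this tuple, comparing the coefficients of each $x^gy^n$ gives $\ell_g=\sum b_kZ_k$.
\end{proof}

\subsection{The main theorem}

\begin{Thm}\label{thm:main}
For every simple Lie algebra $\g$ we have $\cA_{w_0}=\cR=\cU_{w_0}$. In other words, the embedding of {\rm\cite[Theorem 11.10]{GHL2}} induces a ring isomorphism
\[
[\uP]\otimes_\Z\cA_{w_0}\ \xrightarrow{\ \sim\ }\ [\uP]\otimes_{[P]}K_0(\cO^f_\Z).
\]
\end{Thm}

\begin{proof}
The ring $\cA$ is spanned by products of cluster variables. By Proposition~\ref{prop:clusters}(a), such a product $M$ has an expansion \eqref{eq:fusion}. The argument leading to \eqref{eq:key} applies to $M$. In a suitable $J$-seed, the left-hand side of \eqref{eq:key} has sum of coefficients $\sum a_k$, and each $\pi_J\ell_{g+Bn}$ has sum of coefficients at least $1$. Hence
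\[
\sum_{\supp n\subset J}m_n\le\sum_ka_k
\]
for all large $J$. So the expansion of $M$ is finite, and $\cA\subset\cR$. Theorem~\ref{thm:pos} gives $\cR\subset\cU$, and Theorem~\ref{thm:AU} gives $\cU=\cA$.
\end{proof}

\begin{Rem}
(i) The square of a cluster monomial is a cluster monomial. So Theorem~\ref{thm:main} and Proposition~\ref{prop:clusters}(a) say that $\cO^f_\Z$, with its fusion product, is a monoidal categorification of $\cA_{w_0}$ in the sense conjectured in \cite{GHL1,GHL2}. We do not claim that every real simple class is a cluster monomial.

(ii) We have not used the theorem of \cite{HZ} that fusion products of simple modules have finite length. For $\cO_\Z$ we recover it with a bound. Fix a cluster, and let $|\ell_g|\ge1$ be the sum of the coefficients of $\ell_g$ in it. Then the fusion product of $L(g_1),\dots,L(g_k)$ has length at most $|\ell_{g_1}|\cdots|\ell_{g_k}|$.

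(iii) Only one reduced word for $w_0$ was used. So the theorem shows again that the subring $\cA_{w_0}$ of $\hL$ does not depend on this word.
\end{Rem}

\section{Structure of the Grothendieck ring}\label{sec:struct}

Let $\theta_{i,p}\in\cR$ be the $q$-character of the fundamental $U_q(\widehat\g)$-module with highest $\ell$-weight $Y_{i,p}$, where $(i,p+d_i)\in V$. We recall three facts. First, by \cite[\S6]{FM},
\begin{equation}\label{eq:FM}
\theta_{i,p}\in Y_{i,p}+Y_{\nu(i),p+H}^{-1}+\Z\big[Y_{j,s}^{\pm1}\ :\ p<s<p+H\big].
\end{equation}
Secondly, by the Weyl group symmetry of $q$-characters \cite{FH1,FH2}, $\theta_{i,p}$ is unchanged by the substitution
\begin{equation}\label{eq:FH}
Y_{j,s}\longmapsto Q^{w_0}_{j,s-d_j}\big/Q^{w_0}_{j,s+d_j}
\end{equation}
(see the proof of \cite[Proposition 9.3]{GHL2} for the normalization). Thirdly, Oya, Qin and Yakimov \cite{OQY} proved that $\Z[\sG]$ is the upper cluster algebra over $\Z$, with frozen variables not inverted, of the seed of minors of a double reduced word for $(\sw_0,\sw_0)$. Thus $\cU(\bc)\cong\Z[\sG]$.

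Over $\C$ and in types $A,D,E$, the following description is contained in \cite{FL,KLLPW}.

\begin{Thm}\label{thm:struct}
The ring $\cR$ is the polynomial ring in the $\theta_{i,p}$ over its subring $\cU(\bc)\cong\Z[\sG]$. In particular, the rings $\cR$ of types $B_n,C_n,F_4,G_2$ are isomorphic to those of types $A_{2n-1},D_{n+1},E_6,D_4$ respectively.
\end{Thm}

\begin{proof}
We enlarge $\bc$ one letter at a time and apply Lemma~\ref{lem:add} with $\delta=1$. Let $\ba\supset\bc$ be the current factor.

Suppose that the new letter is at the top. It corresponds to a variable $Y_{j,s}$ with $s>0$, and $\ba$ contains all positive letters with height in $[s-H,s)$. Move the negative letters to the bottom of $\bc$. This changes neither $\cF(\ba)$ nor $z_u,z_v$. By Lemma~\ref{lem:shuffle}, we have $z_v/z_u=Y_{j,s}^{-1}$, and all the $Y_{k,p}$ with $s-H\le p<s$ lie in $\cF(\ba)$. By \eqref{eq:FM} we can take $\theta=\theta_{\nu(j),s-H}$.

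Suppose that the new letter is at the bottom. It corresponds to $Y_{i,p}$ with $p\le-H$, and $\ba$ contains all positive letters with height in $(p,p+H]$. Move the negative letters to the top of $\bc$. By Lemma~\ref{lem:shuffle}, the substitution \eqref{eq:FH} sends $Y_{i,p}$ to $z_v/z_u$, and it sends the other variables in \eqref{eq:FM} into $\cF(\ba)$. So we can take $\theta=\theta_{i,p}$.

The first case uses each $\theta_{i,p}$ with $p>-H$ exactly once, and the second case each $\theta_{i,p}$ with $p\le-H$. Since $\cR=\cU$ is the union of the $\cU(\ba)$, the theorem follows.
\end{proof}

\begin{example}
In type $A_1$, the subring $\Z[SL_2]$ is generated by four elements $x_r$, $x_{r-2}$, $Q^{w_0}_r$, $Q^{w_0}_{r-2}$, subject to the $QQ$-relation $Q^{w_0}_rx_{r-2}-Q^{w_0}_{r-2}x_r=1$. In type $B_2$, the ring $\cR$ is a polynomial ring over $\Z[SL_4]$ in the classes of the fundamental modules, which have dimension $4$ or $5$.
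\end{example}

\section{The categories $\cO_w$}\label{sec:w}

For $w\in W$, let $C_w$ be the additive monoid generated by the positive roots $\beta$ with $w^{-1}\beta<0$.

\begin{Def}
A module, or an element of $\hL$, is \emph{$w$-bounded} if its weights lie in a finite union of sets $\lambda-C_w$. We denote by $\cO_w$ the Serre subcategory of $w$-bounded modules in $\cO^f_\Z$, and by $\cR_w$ the span of the $w$-bounded classes $\ell_g$.
\end{Def}

Thus $\cO_e$ consists of the finite-dimensional modules, and $\cO_{w_0}=\cO^f_\Z$. The $w$-bounded elements form a subring of $\hL$. There is no cancellation in \eqref{eq:fusion}, so $\cO_w$ is stable under fusion products and $\cR_w$ is a subring of $\cR$.

Let $(i_1,\dots,i_m)$ be the reduced word used to define $\cU_w$. Complete it to a reduced word $(i_1,\dots,i_l)$ for $w_0$, and extend $\br$ accordingly. Put $u_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=u_{k-1}\alpha_{i_k}$, so that $C_{u_k}$ is generated by $\beta_1,\dots,\beta_k$. Let $\Sigma^{(k)}$ be the seed obtained after the first $k$ splitting steps, and let $\cL_k\subset\hL$ be its Laurent polynomial ring.

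Theorem~\ref{thm:GHL}(d) expands each new variable of $\Sigma^{(k)}$ as a series of Laurent monomials of $\Sigma^{(k-1)}$. By induction on $k$, every Laurent monomial $Z$ of $\Sigma^{(k)}$ has the following two properties.
\begin{enumerate}
\item[(i)] If $\lambda_Z$ is the weight of the leading term of $Z$, all other terms have weights in $\lambda_Z-(C_{u_k}\setminus\{0\})$.
\item[(ii)] The heights $r$ of the variables $x_{i,r}$ occurring in $Z$ are bounded above.
\end{enumerate}

\begin{Lem}\label{lem:descend}
If $f\in\cL_k$ is $u_{k-1}$-bounded, then $f\in\cL_{k-1}$.
\end{Lem}

\begin{proof}
Substitute the series of Theorem~\ref{thm:GHL}(d) in $f$, and expand their inverses as geometric series. We get a convergent sum $f=\sum a_ZZ$ of distinct Laurent monomials of $\Sigma^{(k-1)}$, with $a_Z\ne0$. The weights $\lambda_Z$ lie on finitely many half lines $\lambda-\N\beta_k$, and each weight occurs finitely often. We must show that the sum is finite.

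Consider the coweight $\varphi=-u_{k-1}\big(\sum_{j\neq i_k}\varpi_j^\vee\big)$. We have $\varphi(\beta_k)=0$. For $a<k$, the root $u_{k-1}^{-1}\beta_a$ is negative and different from $-\alpha_{i_k}$, so $\varphi(\beta_a)>0$. Hence a $u_{k-1}$-bounded element has finitely many weights on each level set of $\varphi$.

The numbers $\varphi(\lambda_Z)$ take finitely many values. If the sum is infinite, let $c$ be the largest value taken infinitely often. Subtract from $f$ the finitely many terms with $\varphi(\lambda_Z)>c$. By (i), the result is still $u_{k-1}$-bounded, and its part on the level $\varphi=c$ is the sum of the leading terms of the $a_ZZ$ with $\varphi(\lambda_Z)=c$. These leading monomials are distinct by Lemma~\ref{lem:compare}, and they have infinitely many different weights. This is a contradiction.
\end{proof}

\begin{Thm}\label{thm:w}
For every $\g$ and every $w\in W$ we have $\cU_w=\cR_w$. Thus
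\[
[\uP]\otimes_\Z\cU_w\ \cong\ [\uP]\otimes_{[P]}K_0(\cO_w).
\]
\end{Thm}

\begin{proof}
An element of $\cL_m$ involves finitely many variables. The conditions $(L_v)$ for these variables are the same in $\Sigma^{(m)}$ as in a standard seed with $r_{m+1}\ll0$. Hence $\cU_w=\cU\cap\cL_m$. Elements of $\cL_m$ are $w$-bounded by (i). Conversely, a $w$-bounded element of $\cU\subset\cL_l$ lies in $\cL_m$, by Lemma~\ref{lem:descend} applied for $k=l,\dots,m+1$. With Theorem~\ref{thm:main}, this gives
\[
\cU_w=\{f\in\cR\mid f\text{ is $w$-bounded}\}\ \supset\ \cR_w.
\]
The cluster variables of $\cA_w$ are $w$-bounded simple classes, so $\cA_w\subset\cR_w$.

It remains to exclude cancellations between simple classes which are not $w$-bounded. Let $f=\sum a_g\ell_g\in\cU_w$, a finite sum with $a_g\neq0$. Each $\ell_g$ lies in $\cL_l$. By (ii) and Lemma~\ref{lem:supp}, the heights of the $y_v$ occurring in it are bounded above. Choose a slice $S$ of $\Sigma^{(m)}$ above all these heights and above all negative letters, and put $h=\sum_{s\in S}e_s$. By Lemma~\ref{lem:local}(a) and (b), we have $x^{Nh}\ell_g=\ell_{g+Nh}$ for all $N\ge0$. By Proposition~\ref{prop:loc} applied to $\Sigma^{(m)}$, for $N$ large
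\[
\sum a_g\,\ell_{g+Nh}=x^{Nh}f\ \in\ \cA_w\subset\cR_w .
\]
So every $\ell_{g+Nh}$ in this sum is $w$-bounded. The same is then true of every $\ell_g$, and $f\in\cR_w$.
\end{proof}

\begin{Rem}
The proof of Theorem~\ref{thm:AU} needs the whole negative word for $\sw_0$. For $w\ne w_0$ we have identified the upper cluster algebra, and we make no claim that it equals $\cA_w$.
\end{Rem}

\end{document}
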